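\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{The Sharp Density Threshold for Three-Point Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1986 Bourgain showed that a subset of $\R^3$ of positive density contains congruent copies of all large dilates of any non-degenerate triangle. He also showed that a union of annuli of density $1/4$ can miss arbitrarily large dilates of a three-term progression. Falconer, Kova\v{c} and Yavicoli asked for the critical density $\rho_{\min}(d,n)$ above which a subset of $\R^d$ contains all large dilates of every $n$-point pattern. For three points their upper bound is $1/2$.

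We prove that the annuli are optimal, that is,
$$\rho_{\min}(d,3)~=~1/4 \qquad\mbox{for every } d\ge3 .$$
The same argument answers asymptotically a question of Kravitz: for a prime $p$, the largest set $A\subseteq\Z/p\Z$ with $A+A-2\cdot A\ne\Z/p\Z$ has $(1/4+o(1))p$ elements.
\end{abstract}

\section{Introduction}

A \emph{pattern} is a finite set $T\subseteq\R^d$, $d\ge2$. A set $A\subseteq\R^d$ \emph{contains $T$ at scale $r$} if it contains a congruent copy of $rT$. Let $\rho(T)$ be the smallest number $\rho\ge0$ such that every measurable set of upper Banach density greater than $\rho$ contains $T$ at all sufficiently large scales. Let $\rho_{\min}(d,n)$ be the supremum of $\rho(T)$ over all $n$-point patterns in $\R^d$.

Furstenberg, Katznelson and Weiss \cite{FKW}, Falconer and Marstrand \cite{FM}, and Bourgain \cite{B} proved that $\rho(T)=0$ for two-point patterns. Bourgain extended this to affinely independent patterns of at most $d$ points. On the other hand, his example of concentric annuli gives $\rho(T)\ge1/4$ for three equally spaced collinear points. Graham \cite{Gra} showed that $\rho(T)>0$ whenever $T$ does not lie on a sphere. The obstruction disappears if one accepts approximate copies \cite{FKW}, or if one measures the gap of a three-term progression in a suitable non-Euclidean norm \cite{CMP}.

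The problem of determining $\rho_{\min}(d,n)$ was posed by Falconer, Kova\v{c} and Yavicoli \cite{FKY}. They proved that $\rho_{\min}(d,n)\le(n-2)/(n-1)$ and that $\rho_{\min}(d,n)\to1$ as $n\to\infty$. Kova\v{c} and Santos Sep\v{c}i\'c \cite{KS} obtained near-optimal estimates for large $n$. For three points these results leave $1/4\le\rho_{\min}(d,3)\le1/2$. As far as we know, no positive value of $\rho(T)$ has been determined.

We show that
\begin{equation}\label{eq:main}
\rho_{\min}(d,3)~=~\frac14\qquad\mbox{for every } d\ge3 ,
\end{equation}
and that the supremum is attained by the three-term progression. In particular, for every three-point pattern and every measurable three-coloring of $\R^3$, some color class contains the pattern at all large scales. The annuli show that this fails for four colors. Our argument does not cover the plane (see Section \ref{sec:concl}).

The proof also applies to a problem in additive number theory. For a prime $p$, let $k(p)$ be the largest size of a set $A\subseteq\Z/p\Z$ for which $\{x+z-2y : x,y,z\in A\}$ is not the whole group. Kravitz asked how large $k(p)$ is. An interval gives $k(p)\ge\lfloor p/4\rfloor$, and Lev, Matolcsi, Pach and Varga \cite{LMPV} proved that $k(p)\le 2p/7$ for $p>3$. We show that
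\begin{equation}\label{eq:krav}
k(p)~=~\Big(\frac14+o(1)\Big)\,p .
\end{equation}

The annuli work because the second difference of $|x|^2$ along a progression depends only on its gap. We use the same identity in the opposite direction. After lifting the set to a paraboloid, copies of a collinear pattern at one prescribed scale become solutions of a single inhomogeneous linear equation. A restriction estimate of Guth \cite{Gu} then transfers the problem to a compact connected abelian group, where we prove the bound $1/4$. This use of restriction estimates follows Green's transference method \cite{Gre}, and the pigeonholing over lacunary scales goes back to \cite{B}. The passage from $\Z/p\Z$ to a connected group is in the spirit of Candela and Sisask \cite{CS}.

\section{Preliminaries}
\label{sec:prel}

We write $|A|$ for the Lebesgue measure of a subset of $\R^d$, and for the Haar probability measure of a subset of a compact group. The \emph{upper Banach density} of $A\subseteq\R^d$ is
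$$\limsup_{R\to\infty}\ \sup_x\ \frac{|A\cap B(x,R)|}{|B(x,R)|}.$$
If it exceeds $\beta$, then for every $\ell$ there is a cube of side $\ell$ in which $A$ has density at least $\beta$. All cubes are axis-parallel. For a scalar $t$, the set $tA$ is always the dilate $\{ta:a\in A\}$.

Put $e(t)=e^{2\pi it}$, $Q_0=[0,1]^d$ and $P(x)=(x,|x|^2)\in\R^{d+1}$. For measurable $E\subseteq Q_0$ define
$$F_E(\omega)~=~\int_E e(-\omega\cdot P(x))\,dx\qquad(\omega\in\R^{d+1}),$$
and let $\Phi=F_{Q_0}$. These functions are bounded by $1$, and are Lipschitz with a constant that depends only on $d$.

We rely on three known theorems. The first is Bourgain's simplex theorem \cite{B} (see \cite{LM} for upper Banach density): $\rho(T)=0$ for every non-collinear triple $T\subseteq\R^d$, $d\ge3$.

The second is due to Guth \cite[Theorem 1.1]{Gu}. The Fourier extension operator of the truncated paraboloid in $\R^n$ is bounded from $L^p$ to $L^p(\R^n)$ if $p>2\frac{3n+1}{3n-3}$ and $n$ is odd, or if $p>2\frac{3n+2}{3n-2}$ and $n$ is even. For $n=d+1\ge4$ the exponent $p=2.9$ is admissible. After rescaling $Q_0$ into the unit ball, we obtain
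\begin{equation}\label{eq:guth}
\int_{\R^{d+1}}|F_E(\omega)|^{2.9}\,d\omega~\le~C_d\qquad(d\ge3,\ E\subseteq Q_0).
\end{equation}
In particular, the norms $\|F_E\|_3$ are uniformly bounded. Since $\Phi$ is Lipschitz, it also follows that $\Phi(\omega)\to0$ as $|\omega|\to\infty$.

The third is Kneser's inequality \cite{K}: $|X+Y|\ge\min\{1,|X|+|Y|\}$ for non-empty compact subsets of a torus $K$. It implies that non-empty compact sets $X,Y,Z\subseteq K$ satisfy
\begin{equation}\label{eq:kneser}
X+Y+Z\ne K\quad\Longrightarrow\quad|X|+|Y|+|Z|\le1 .
\end{equation}

A collinear triple is similar to $\{0,\lambda,1\}$ for some $0<\lambda\le1/2$. Throughout, $\mu=1-\lambda$. An \emph{$r$-copy} is a triple $x,y,z$ with $y=\mu x+\lambda z$ and $|x-z|=r$. Every $r$-copy satisfies
\begin{equation}\label{eq:ident}
\mu|x|^2+\lambda|z|^2-|y|^2~=~\lambda\mu r^2 .
\end{equation}

\section{Bourgain's Construction}
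\label{sec:annuli}

We first recall the lower bound from \cite{B}. The underlying coloring appears already in the work of Erd\H{o}s et al.\ \cite{E}. Let $\lambda=1/2$ and
$$A~=~\{x\in\R^d : |x|^2\in[0,1/4)+\Z\}.$$
The fraction of the shell $\{n\le|x|^2<n+1\}$ that lies in $A$ tends to $1/4$, so $A$ has upper Banach density at least $1/4$. For $x,y,z\in A$ the number $|x|^2+|z|^2-2|y|^2$ lies in $(-1/2,1/2)+\Z$. For an $r$-copy this number equals $r^2/2$, by (\ref{eq:ident}). Thus $A$ has no $r$-copy when $r^2$ is an odd integer, and $\rho_{\min}(d,3)\ge1/4$. The same holds with any translate of $[0,1/4)$, which gives the four-coloring mentioned above.

\section{Our Upper Bound}
\label{sec:upper}

In this section we deduce (\ref{eq:main}) and (\ref{eq:krav}) from the next lemma, which is proved in Section \ref{sec:groups}. Let $V$ be a countable vector space over the field $\Q(\lambda)$, and let $G$ be the compact dual of the discrete group $V$. Non-zero scalars act on $G$ as measure-preserving automorphisms. For a measurable function $h:G\to[0,1]$ and $c\in G$, put
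\begin{equation}\label{eq:N}
N_h(c)~=~\int_G\!\int_G h(x)h(z)h(\mu x+\lambda z-c)\,dx\,dz
~=~\sum_{\gamma\in V}\hat h(\mu\gamma)\,\hat h(\lambda\gamma)\,\overline{\hat h(\gamma)}\,\gamma(c).
\end{equation}
The series converges absolutely.

\begin{lemma}\label{lm:group}
If $\int_G h>1/4$, then $N_h(c)>0$ for every $c\in G$.
\end{lemma}

Fix $d\ge3$. By the simplex theorem it suffices to consider collinear patterns. Suppose for contradiction that $A\subseteq\R^d$ has upper Banach density greater than $1/4$, and has no $r$-copy for an unbounded set of values $r$. We call these values \emph{missed}. Fix $\alpha$ and $\beta$ such that $1/4<\alpha<\beta$ and $\beta$ is smaller than the density of $A$.

We detect copies in a set $E\subseteq Q_0$ by the integral
$$I(E,r)~=~\int_{\R^{d+1}}F_E(\mu\omega)\,F_E(\lambda\omega)\,\overline{F_E(\omega)}\;e(\lambda\mu r^2\omega_{d+1})\,d\omega .$$
It converges absolutely, by (\ref{eq:guth}) and H\"older's inequality.

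\begin{lemma}\label{lm:count}
Let $1/4\le r\le1/2$. Then $I(Q_0,r)>0$. If $E\subseteq Q_0$ is compact and has no $r$-copy, then $I(E,r)=0$.
\end{lemma}

\begin{proof}
Let $\nu$ be the image of Lebesgue measure on $E^3$ under the map
$$\Psi(x,y,z)=\mu P(x)+\lambda P(z)-P(y).$$
Its Fourier transform $F_E(\mu\omega)F_E(\lambda\omega)\overline{F_E(\omega)}$ is integrable. Hence $\nu$ has a continuous density, whose value at $w=(0,\lambda\mu r^2)$ is $I(E,r)$. By (\ref{eq:ident}), $\Psi(x,y,z)=w$ if and only if $x,y,z$ is an $r$-copy. If $E$ has no $r$-copy, then $w$ lies outside the compact set $\Psi(E^3)$, and the density vanishes at $w$.

Now take an $r$-copy in the interior of $Q_0$. The map $\Psi$ is a submersion there. Indeed, moving $y$ changes the first $d$ coordinates of $\Psi$ arbitrarily, and stretching the copy changes only the last one, at a non-zero rate. So for $E=Q_0$ the measure $\nu$ dominates a positive multiple of Lebesgue measure near $w$.
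\end{proof}

Next, we find a missed scale at which the large values of $F_E$ come from well-separated translates of $\Phi$, and at which approximate linear relations among their centers are almost exact.

\begin{lemma}\label{lm:scale}
For every $\delta>0$ and every finite set $\Sigma\subseteq\R$ there are a compact set $E\subseteq Q_0$, a number $r\in[1/4,1/2]$, and a finite non-empty set $\Gamma\subseteq\R^{d+1}$ with the following properties.
\begin{enumerate}
\item[(i)] $|E|>\alpha$, and $E$ has no $r$-copy.
\item[(ii)] Every sum $\sum_{\gamma\in\Gamma}\sigma_\gamma\gamma$ with all $\sigma_\gamma\in\Sigma$ has norm less than $\delta$ or greater than $1/\delta$.
\item[(iii)] For every $\omega\in\R^{d+1}$ there is $\gamma\in\Gamma$ such that
$$|F_E(\omega+\xi)-F_E(\gamma)\,\Phi(\omega+\xi-\gamma)|\le\delta\qquad\mbox{whenever }|\xi|\le1/\delta .$$
\end{enumerate}
\end{lemma}

\begin{proof}
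We may assume that $0,\pm1\in\Sigma$. Choose $\eta>0$ sufficiently small in terms of $\delta$ and $\beta-\alpha$. Then choose $\kappa\in(0,\delta/6)$ sufficiently small in terms of $\eta$ and $d$, and an integer $m\ge|\Sigma|^{3/\eta}/\eta$.

A \emph{model} is an expression $g(x)=\sum_{i=1}^n c_i\,e(\omega_i\cdot P(x))$ with $n\ge1$ and all $|c_i|\le1$. Its \emph{cost} on a cube $Q$ is
$$\frac1{|Q|}\int_Q|1_A-g|^2+\eta n .$$
Let $D(Q)\le1+\eta$ be the infimum of the costs of all models on $Q$.

For a cube $Q=b+\ell Q_0$ and $\omega=(v,t)\in\R^d\times\R$, put $\omega^Q=(\ell(v+2tb),\ell^2t)$. The map $\omega\mapsto\omega^Q$ is a linear bijection, and $\omega\cdot P(b+\ell x)-\omega^Q\cdot P(x)$ does not depend on $x$. If $Q'\subseteq Q$ is a cube of side $\eps\ell$, then
\begin{equation}\label{eq:shrink}
|\omega^{Q'}|~\le~3\sqrt d\,\eps\,|\omega^Q| .
\end{equation}

Choose missed values $r_1,\dots,r_J$ and powers of two $\ell_1,\dots,\ell_J$ such that $r_j/\ell_j\in[1/4,1/2]$ and $\ell_{j+1}>3\sqrt d\,\kappa^{-2}\ell_j$. Take a cube $Q^*$ of side $\ell_J$ in which $A$ has density at least $\beta$. For each $j$ partition $Q^*$ into cubes of side $\ell_j$, the cubes of \emph{level} $j$, and let $D_j$ be the average of $D$ over them. The cost of a model on a cube is the average of its costs on the subcubes. Hence $0\le D_1\le\dots\le D_J\le2$. If $J$ is large enough, there is an index $j_0$ with $D_{j_0+m}-D_{j_0}\le\eta$.

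For each cube of level $j_0+m$ fix a model whose cost is within $\eta$ of the infimum. It has at most $3/\eta$ terms. Pick $x\in Q^*$ and $j\in\{j_0,\dots,j_0+m-1\}$ uniformly and independently. Let $Q$ be the cube of level $j$ that contains $x$, and let $g$ be the model of its ancestor of level $j_0+m$. Consider three events.
\begin{enumerate}
\item[(a)] The density of $A$ in $Q$ exceeds $\alpha$. This has probability at least $\beta-\alpha$.
\item[(b)] The cost of $g$ on $Q$ is at most $D(Q)+\sqrt\eta$. The difference between this cost and $D(Q)$ is non-negative and has mean at most $2\eta$. So (b) fails with probability at most $2\sqrt\eta$.
\item[(c)] No sum $\sum_i\sigma_i\omega_i^Q$, with $\sigma_i\in\Sigma$ and $\omega_i$ the frequencies of $g$, has norm in $[\kappa,1/\kappa]$. For fixed $x$, each choice of coefficients violates this for at most one $j$, by (\ref{eq:shrink}). So (c) fails with probability at most $\eta$.
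\end{enumerate}
Since $\eta$ is small, we can fix $Q$ and $g$ for which all three events hold. Rescale $Q$ to $Q_0$. Then $A\cap Q$ becomes a set $E'$ with no $r$-copy, where $r=r_j/\ell_j$. The model becomes $\sum_i c_i\,e(\gamma_i\cdot P(x))$, with $\gamma_i=\omega_i^Q$ and new coefficients $|c_i|\le1$. Let $\Gamma$ be the set of the $\gamma_i$. Choose a compact set $E\subseteq E'$ with $|E|>\alpha$ and $|E'\setminus E|\le\eta^{1/4}$. Now (i) and (ii) hold.

For any $\omega$, the number $u=F_{E'}(\omega)-\sum_ic_i\Phi(\omega-\gamma_i)$ is the inner product in $L^2(Q_0)$ of the error of the model with $e(\omega\cdot P)$. By appending one term of frequency $\omega$ we can lower the cost by at least $\min\{|u|,1\}^2-\eta$. Thus (b) gives $|u|\le2\eta^{1/4}$, and
\begin{equation}\label{eq:approx}
\Big|F_E(\omega)-\sum_ic_i\Phi(\omega-\gamma_i)\Big|~\le~3\eta^{1/4}\qquad\mbox{for all }\omega .
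\end{equation}
Given $\omega$, let $\gamma\in\Gamma$ be nearest to it, and let $C$ be the sum of those $c_i$ for which $|\gamma_i-\gamma|<\kappa$. By (c), every other $\gamma_i$ is at distance more than $1/\kappa$ from $\gamma$. It is therefore at distance more than $1/(2\kappa)$ from $\omega$, and more than $1/(3\kappa)$ from $\omega+\xi$ when $|\xi|\le1/\delta$. There are at most $3/\eta$ terms, and $\Phi$ is Lipschitz and vanishes at infinity. So for small $\kappa$, (\ref{eq:approx}) yields
$$|F_E(\omega+\xi)-C\,\Phi(\omega+\xi-\gamma)|\le4\eta^{1/4}.$$
The case $\omega=\gamma$, $\xi=0$ gives $|F_E(\gamma)-C|\le4\eta^{1/4}$. This proves (iii), provided $8\eta^{1/4}\le\delta$.
\end{proof}

Apply Lemma \ref{lm:scale} with $\delta=1/n$ and with finite sets $\Sigma_n$ that increase to $\Q(\lambda)$. Denote the outcome by $E_n,r_n,\Gamma_n$, and put $F_n=F_{E_n}$. From now on, limits in $n$ are taken along a fixed non-principal ultrafilter.

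Let $M$ be the $\Q(\lambda)$-linear span of all sequences $(\gamma_n)$ with $\gamma_n\in\Gamma_n$. By (ii), every $\gamma\in M$ satisfies
\begin{equation}\label{eq:dich}
\lim|\gamma_n|=0\qquad\mbox{or}\qquad\lim|\gamma_n|=\infty .
\end{equation}
Let $W$ be the quotient of $M$ by the subspace of sequences of the first kind. Since the $F_n$ are uniformly Lipschitz, $f(\gamma)=\lim F_n(\gamma_n)$ is a well-defined function on $W$. Note that $f(0)\ge\alpha$.

By (iii), every sequence $(\omega_n)$ in $\R^{d+1}$ satisfies one of two alternatives. Either $\lim F_n(\omega_n+\xi)=0$ for all $\xi$, or there is $\gamma\in M$ for which $\zeta=\lim(\omega_n-\gamma_n)$ is finite and
\begin{equation}\label{eq:alt}
\lim F_n(\omega_n+\xi)~=~f(\gamma)\,\Phi(\zeta+\xi)\qquad\mbox{for all }\xi .
\end{equation}
If $(\omega_n)$ itself belongs to $M$, then $\zeta=0$ in the second alternative, by (\ref{eq:dich}). In either alternative we conclude that
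\begin{equation}\label{eq:profile}
\lim F_n(\gamma_n+\xi)~=~f(\gamma)\,\Phi(\xi)\qquad\mbox{for all }\gamma\in M,\ \xi\in\R^{d+1}.
\end{equation}

\begin{lemma}\label{lm:model}
The function $f$ is supported on a countable subspace $V\subseteq W$. On the dual $G$ of $V$ there is a function $h:G\to[0,1]$ with $\hat h=f$.
\end{lemma}

\begin{proof}
By (\ref{eq:dich}) and the decay of $\Phi$, the functions $e(\gamma_n\cdot P)$ for distinct $\gamma\in W$ are orthonormal in $L^2(Q_0)$ in the limit. Bessel's inequality gives $\sum|f(\gamma)|^2\le1$. Let $V$ be the span of the support of $f$. For finitely many coefficients $b_\gamma$ we have
$$0~\le~\sum_{\gamma,\gamma'}b_\gamma\overline{b_{\gamma'}}\,f(\gamma-\gamma')
~=~\lim\int_{E_n}\Big|\sum_\gamma b_\gamma\,e(-\gamma_n\cdot P)\Big|^2~\le~\sum_\gamma|b_\gamma|^2 .$$
Hence both $f$ and $1_{\{0\}}-f$ are positive definite on $V$. By Bochner's theorem they are the Fourier transforms of two non-negative measures on $G$. These measures add up to Haar measure, and we let $h$ be the density of the first.
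\end{proof}

The map $\gamma\mapsto\lim e(\lambda\mu r_n^2(\gamma_n)_{d+1})$ is a character of $V$. So it equals $\gamma\mapsto\gamma(c)$ for some $c\in G$.

\begin{lemma}\label{lm:zero}
$N_h(c)=0$.
\end{lemma}

\begin{proof}
Fix $\eps>0$. The set $V_\eps=\{\gamma:|f(\gamma)|>\eps\}$ is finite; fix a representative sequence for each of its elements. Choose $R\ge1/\eps$ such that $|\Phi(\xi)|\le\eps$ for $|\xi|\ge R$. Let $U_n$ be the union of the balls $B(\gamma_n,R)$ over $\gamma\in V_\eps$.

If $\omega_n\notin U_n$ for all $n$, then $\lim|F_n(\omega_n)|\le\eps$, because in (\ref{eq:alt}) either $|f(\gamma)|\le\eps$ or $|\zeta|\ge R$. Hence the supremum of $|F_n|$ outside $U_n$ has limit at most $\eps$. By (\ref{eq:guth}), the $L^3$ norm of $F_n$ outside $U_n$ has limit $O(\eps^{1/30})$. By H\"older's inequality, the same bound applies to the contribution of the complement of $U_n$ to $I(E_n,r_n)$. The implied constants depend only on $d$ and $\lambda$.

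By (\ref{eq:dich}), the balls that form $U_n$ are disjoint for all $n$ in some member of the ultrafilter. By equicontinuity, the convergence in (\ref{eq:profile}) is uniform on $|\xi|\le R$. Also, $I(E_n,r_n)=0$ by Lemma \ref{lm:count}. With $r=\lim r_n$ we obtain
$$\Big(\sum_{\gamma\in V_\eps}f(\mu\gamma)f(\lambda\gamma)\overline{f(\gamma)}\,\gamma(c)\Big)
\int_{|\xi|\le R}\Phi(\mu\xi)\Phi(\lambda\xi)\overline{\Phi(\xi)}\,e(\lambda\mu r^2\xi_{d+1})\,d\xi~=~O(\eps^{1/30}).$$
As $\eps\to0$ this becomes $N_h(c)\,I(Q_0,r)=0$, and $I(Q_0,r)>0$ by Lemma \ref{lm:count}.
\end{proof}

Since $\int h=f(0)\ge\alpha>1/4$, Lemma \ref{lm:zero} contradicts Lemma \ref{lm:group}. This proves (\ref{eq:main}).

We turn to (\ref{eq:krav}), where $\lambda=1/2$. Suppose that for some $\alpha>1/4$ there are odd primes $p_n\to\infty$, sets $A_n\subseteq\Z/p_n\Z$ with at least $\alpha p_n$ elements, and residues $c_n$ such that $2c_n\notin A_n+A_n-2A_n$. Put $f_n(t)=p_n^{-1}\sum_{x\in A_n}e(-tx/p_n)$. Then
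\begin{equation}\label{eq:modp}
\sum_{t\in\Z/p_n\Z}f_n(t/2)^2\,\overline{f_n(t)}\,e(tc_n/p_n)~=~0 .
\end{equation}
Let $W$ be the ultraproduct of the groups $\Z/p_n\Z$. It is a vector space over $\Q$. Put $f(\gamma)=\lim f_n(\gamma_n)$. The proof of Lemma \ref{lm:model}, with the characters of $\Z/p_n\Z$ in place of $e(\gamma_n\cdot P)$, gives $V$, $G$ and $h$ with $\int h\ge\alpha$. Define $c\in G$ by $\gamma(c)=\lim e(\gamma_nc_n/p_n)$. By Parseval's identity, the terms of (\ref{eq:modp}) with $|f_n(t)|\le\eps$ contribute at most $\eps$, and there are at most $\eps^{-2}$ other terms. In the limit the latter are indexed by a finite subset of $V$ that contains $V_\eps$. Letting $\eps\to0$ gives $N_h(c)=0$, again contrary to Lemma \ref{lm:group}.

\section{Inhomogeneous Equations in Compact Groups}
\label{sec:groups}

It remains to prove Lemma \ref{lm:group}. Call $\lambda\in(0,1/2]$ \emph{special} if
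\begin{equation}\label{eq:special}
\lambda=\mu,\qquad\lambda=\mu^2,\qquad\lambda=\mu^3,\qquad\mbox{or}\qquad\lambda^2=\mu^3 .
\end{equation}
For all other values, the zero frequency dominates the series (\ref{eq:N}). For the four special values we use the $2$-torsion of a torus.

\begin{lemma}\label{lm:generic}
Lemma \ref{lm:group} holds if $\lambda$ is not special.
\end{lemma}

\begin{proof}
Put $\alpha=\int h$. Split $V\setminus\{0\}$ into two sets $V^+$ and $-V^+$, each invariant under positive scalars. In this proof $\gamma$ ranges over $V^+$. Put
$$\mathcal E=\sum_\gamma|\hat h(\gamma)|^2\le\frac{\alpha(1-\alpha)}2,\qquad
\mathcal S=\sum_\gamma|\hat h(\gamma)\hat h(\mu\gamma)\hat h(\lambda\gamma)| .$$
Then $N_h(c)\ge\alpha^3-2\mathcal S$.

Let $s=\ln(1/\mu)$ and $t=\ln(\mu/\lambda)$. As $\lambda$ is not special, $s,t>0$ and $t/s\notin\{1/2,1,2\}$. For $u\in\Z s+\Z t$ write $x_u=x_u(\gamma)=|\hat h(\exp(-u)\gamma)|$ and $\Pi(u)=\sum_\gamma x_0^2x_u^2$. Then $\sum_\gamma x_u^2x_v^2=\Pi(u-v)$, and
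\begin{equation}\label{eq:Pi}
\Pi(-u)=\Pi(u)\le\Pi(0),\qquad\Pi(0)+2\sum_{u>0}\Pi(u)\le\mathcal E^2 .
\end{equation}
Counting each term of $\mathcal S$ once for each of its three factors gives $3\mathcal S=\sum_\gamma x_0y$, where
$$y~=~x_sx_{s+t}+x_{-s}x_t+x_{-t}x_{-s-t}.$$
By the Cauchy--Schwarz inequality, $9\mathcal S^2\le\mathcal E\sum_\gamma y^2$.

The three squares in $y^2$ contribute $\Pi(t)+\Pi(s+t)+\Pi(s)$ to $\sum_\gamma y^2$. A cross term $2(ab)(a'b')$ is at most $a^2a'^2+b^2b'^2$, and also at most $a^2b'^2+b^2a'^2$. This gives two bounds for each cross term:
$$\begin{array}{l|l|l}
\mbox{sum over $\gamma$ of}&\mbox{first bound}&\mbox{second bound}\\ \hline
2x_sx_{s+t}\,x_{-s}x_t&\Pi(2s)+\Pi(s)&\Pi(t-s)+\Pi(2s+t)\\
2x_{-s}x_t\,x_{-t}x_{-s-t}&\Pi(2t)+\Pi(t)&\Pi(t-s)+\Pi(s+2t)\\
2x_sx_{s+t}\,x_{-t}x_{-s-t}&\Pi(2s+2t)+\Pi(s+t)&\Pi(2s+t)+\Pi(s+2t)
\end{array}$$
We give weight $1/3$ to the first bounds and weight $2/3$ to the second, and obtain
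\begin{align*}
\sum_\gamma y^2~\le~&\frac43\big(\Pi(s)+\Pi(t)+\Pi(s+t)+\Pi(t-s)+\Pi(2s+t)+\Pi(s+2t)\big)\\
&+\frac13\big(\Pi(2s)+\Pi(2t)+\Pi(2s+2t)\big).
\end{align*}
The right-hand side is symmetric in $s$ and $t$, so assume that $s<t$. Since $t\ne2s$, the eight arguments other than $2s$ are positive and distinct. By (\ref{eq:Pi}),
$$\sum_\gamma y^2~\le~\frac23\big(\mathcal E^2-\Pi(0)\big)+\frac13\Pi(0)~\le~\frac23\,\mathcal E^2 .$$
Hence $\mathcal S^2\le\frac2{27}\mathcal E^3$, and $2\mathcal S\le(\alpha(1-\alpha)/3)^{3/2}$. For $\alpha>1/4$ this is less than $\alpha^3$.
\end{proof}

From now on $\lambda$ is special, and $\theta=1/\lambda$. In the four cases of (\ref{eq:special}), the minimal polynomial of $\theta$ is, respectively,
$$X-2,\qquad X^2-3X+1,\qquad X^3-4X^2+3X-1,\qquad X^3-3X^2+2X-1 .$$
Each is irreducible modulo $2$. Thus $\Z[\theta]/2\Z[\theta]$ is the field $\F_q$, with $q=2,4,8,8$, respectively. Evaluating the polynomials at $1$ and at $0$ shows that $\theta-1$ is always a unit of $\Z[\theta]$, and that $\theta$ is a unit when $q>2$.

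The proof of the next lemma makes two summands invariant under larger and larger finite subgroups without enlarging their sum. For $q=2$ each step is the classical Dyson transform.

\begin{lemma}\label{lm:torus}
Let $K$ be a torus on which $\Z[\theta]$ acts by continuous endomorphisms. If $S\subseteq K$ is compact and $|S|>1/4$, then $S+(\theta-1)S-\theta S=K$.
\end{lemma}

\begin{proof}
Suppose that the sum misses a point $c$. Refine the chain of $2^n$-torsion subgroups of $K$ to a chain of finite $\Z[\theta]$-modules $\{0\}=H_0\subset H_1\subset\cdots$ with $H_{k+1}/H_k\cong\F_q$. Their union is dense in $K$. We show by induction that for every $k$ there are non-empty compact $H_k$-invariant sets $A,B\subseteq S+H_k$ with
\begin{equation}\label{eq:inv}
|A|+|B|>\frac12,\qquad A+(\theta-1)B\subseteq S+(\theta-1)S .
\end{equation}
This suffices. Indeed, the compact set $S+(\theta-1)S$ then contains a coset of every $H_k$, so it equals $K$, which is a contradiction. For $k=0$ take $A=B=S$.

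Suppose that $A$ and $B$ are given for $k$, and put $C=S+H_k\supseteq A\cup B$. Since $A$ is $H_k$-invariant,
\begin{equation}\label{eq:miss}
c\notin A+(\theta-1)B-(\theta S+H_k),\qquad\mbox{and so}\qquad c\notin A+(\theta-1)B-\theta C .
\end{equation}
Call the cosets of $H_{k+1}$ \emph{cells}. An $H_k$-invariant set meets each cell in a union of $H_k$-cosets. We call this intersection a \emph{fiber}, and regard it as a subset of $\F_q$, defined up to translation. For $1\le i\le q$ let $A_i$ be the union of the cells in which the fiber of $A$ has at least $i$ elements. Define $B_i$ and $C_i$ in the same way. These sets are compact. Put $a_i=|A_i|$, $b_i=|B_i|$, $j'=q+1-j$, and $w_j=a_{j'}+b_j$. Then
\begin{equation}\label{eq:total}
\sum_{j=1}^qw_j~=~\sum_{i=1}^q(a_i+b_i)~=~q(|A|+|B|)~>~\frac q2 .
\end{equation}
Two subsets of $\F_q$ whose sizes add up to more than $q$ have sum $\F_q$. Hence $A_{j'}+(\theta-1)B_j\subseteq A+(\theta-1)B$. If $A_{j'}$ and $B_j$ are non-empty and $w_j>1/2$, then they satisfy (\ref{eq:inv}) for $k+1$. So assume that
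\begin{equation}\label{eq:stuck}
w_j\le1/2\qquad\mbox{whenever $A_{j'}$ and $B_j$ are both non-empty.}
\end{equation}
We derive a contradiction.

First let $q=2$, so that $\theta=2$. By (\ref{eq:total}), some $w_j$ exceeds $1/2$. By (\ref{eq:stuck}), one of $A_{j'}$ and $B_j$ is empty, and so the other has measure greater than $1/2$. Hence $|S+H_{k+1}|>1/2$. The preimage of $2S+H_k$ under doubling contains $S+H_{k+1}$, and doubling preserves Haar measure. Thus $|2S+H_k|>1/2$. Together with (\ref{eq:inv}) and (\ref{eq:miss}), this contradicts (\ref{eq:kneser}).

Now let $q\in\{4,8\}$. Then $\theta$ and $\theta-1$ are automorphisms of $K$. Let $A',B',C'$ be non-empty compact unions of cells. Suppose that $X+(\theta-1)Y-\theta Z=\F_q$ for all fibers $X$ of $A$ in $A'$, $Y$ of $B$ in $B'$, and $Z$ of $C$ in $C'$. Then $c\notin A'+(\theta-1)B'-\theta C'$ by (\ref{eq:miss}), and (\ref{eq:kneser}) gives
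\begin{equation}\label{eq:rule}
|A'|+|B'|+|C'|\le1 .
\end{equation}
In particular, (\ref{eq:rule}) holds for non-empty $A_i,B_j,C_l$ if two of the three indices add up to more than $q$. Below we use only that $1$, $\theta-1$ and $\theta$ are units with distinct images in $\F_q$, so the roles of $A$ and $B$ can be exchanged. Let $m$ be the largest size of a fiber of $A$ or $B$. We may assume that $B_m\ne\emptyset$.

\medskip\noindent\emph{Case 1: $m\ge3q/4$.}
Put $\ell=q-m$. The indices $\ell<j\le m$ split into $q/2-\ell\ge\ell$ pairs $\{j,j'\}$, and $B_j\ne\emptyset$ for all of them. Applying (\ref{eq:rule}) to $A_1,B_j,C_{j'}$ and to $A_{j'},B_j,C_1$ gives
\begin{align}
a_1+b_j+b_{j'}&\le1,\label{eq:I}\\
w_j+\max\{a_1,b_1\}&\le1\qquad\mbox{if }A_{j'}\ne\emptyset .\label{eq:II}
\end{align}
We claim that every pair satisfies
$$w_j+w_{j'}\le1\qquad\mbox{and}\qquad w_j+w_{j'}+a_1+b_1\le2 .$$
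If $A_j$ and $A_{j'}$ are both non-empty, use (\ref{eq:stuck}) and (\ref{eq:II}). Otherwise assume that $A_j=\emptyset$, so that $w_{j'}=b_{j'}$. The first inequality then follows from (\ref{eq:I}). If $A_{j'}\ne\emptyset$, the second is the sum of $w_j+b_1\le1$ and $b_{j'}+a_1\le1$. If $A_{j'}=\emptyset$, it is the sum of (\ref{eq:I}) and $b_1\le1$.

Use the second inequality for $\ell$ of the pairs and the first for the others. We get
$$\sum_{i=1}^q(a_i+b_i)~\le~\ell(a_1+b_1)+\sum_{\ell<j\le m}w_j~\le~2\ell+\Big(\frac q2-2\ell\Big)~=~\frac q2 ,$$
contrary to (\ref{eq:total}).

\medskip\noindent\emph{Case 2: $m<3q/4$.}
Here $m\le2$ if $q=4$, and $m\le5$ if $q=8$. We first show that
\begin{equation}\label{eq:types}
a_1+b_{q/2}\le1,\qquad\mbox{and}\qquad a_2+b_3\le1\quad\mbox{if }q=8 .
\end{equation}
Say that two $(q/2)$-subsets of $\F_q$ have the same \emph{type} if one is a translate of the other or of its complement. Two such subsets of different types have sum $\F_q$. A $3$-subset of $\F_8$ spans an affine plane over $\F_2$, and its \emph{type} is the direction of this plane. Two $3$-subsets of different types have a sum of size $7$, since the second meets the two translates of the plane of the first in two points and one point. Adding any two-element set to this sum gives $\F_8$.

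Let $\sigma=(\theta-1)/\theta\in\F_q\setminus\{0,1\}$. Multiplication by $\sigma$ fixes no type. Otherwise some $(q/2)$-subset (in the second case, a plane) would be invariant under a map $x\mapsto\sigma^2x+b$. As $q-1$ is an odd prime, the orbits of such a map have sizes $1$ and $q-1$, so this is impossible.

Let $(i,j)$ be $(1,q/2)$, or $(2,3)$ with $q=8$. We may assume that $a_i,b_j>0$, since otherwise $a_i+b_j\le1$ trivially. For a type $\tau$ of $j$-subsets, let $B^\tau$ be the union of the cells in which the fiber of $B$ contains a subset of type $\tau$. These sets are compact and their union is $B_j$. Choose $\tau$ with $|B^\tau|$ maximal, and let $C'$ be the union of all $B^{\tau'}$ with $\tau'\ne\sigma\tau$. Then $C'$ contains $B^\tau$, so it is non-empty, and
$$|C'|~\ge~b_j-|B^{\sigma\tau}|~\ge~b_j-|B^\tau| .$$
Since $C\supseteq B$ and $(\theta-1)Y-\theta Z=\theta(\sigma Y+Z)$ in $\F_q$, the rule (\ref{eq:rule}) applies to $A_i,B^\tau,C'$. It gives $a_i+b_j\le1$, which proves (\ref{eq:types}).

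For $q=4$, we add $a_1+b_2\le1$ to its counterpart $b_1+a_2\le1$ and contradict (\ref{eq:total}). For $q=8$ we have $a_1+b_4+b_5\le1$. This follows from (\ref{eq:types}) if $B_5=\emptyset$, and from (\ref{eq:rule}) for $A_1,B_4,C_5$ otherwise. Add to it $a_2+b_3\le1$ and the two inequalities with $A$ and $B$ exchanged. The result is $\sum_i(a_i+b_i)\le4$, again contrary to (\ref{eq:total}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:group}]
By Lemma \ref{lm:generic} we may assume that $\lambda$ is special. Suppose that $N_h(c)=0$, and let $Y=\{h>0\}$. Then $|Y|>1/4$. After the substitution $y=\mu x+\lambda z-c$, we see that the pairs $(x,y)\in G^2$ for which
$$x,\qquad y,\qquad z=\theta y-(\theta-1)x+\theta c$$
all lie in $Y$ form a null set.

Let $L\subseteq V$ be a finitely generated $\Z[\theta]$-submodule. It is a free abelian group of finite rank, so its dual $K$ is a torus on which $\Z[\theta]$ acts. Let $\pi:G\to K$ be the restriction map, and let $u:K\to[0,1]$ be the density of $Y$ in the cosets of $\ker\pi$. As $L$ increases to $V$, the function $u\circ\pi$ tends to $1_Y$ in $L^2(G)$. Hence we can fix $L$ so that $S_0=\{u>2/3\}$ has measure greater than $1/4$.

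Choose $x,y\in G$ uniformly, and condition on $\pi(x)$ and $\pi(y)$. Since $\theta-1$ is an automorphism of $\ker\pi$, each of $x,y,z$ is then uniform in its coset of $\ker\pi$. If $\pi(x),\pi(y),\pi(z)\in S_0$, then by the union bound $x,y,z\in Y$ with positive conditional probability. Consequently, with $c'=\pi(\theta c)$, the pairs $(x,y)\in S_0^2$ with $\theta y-(\theta-1)x+c'\in S_0$ form a null subset of $K^2$.

It follows that no three Lebesgue density points $x_0,y_0,z_0$ of $S_0$ satisfy $z_0=\theta y_0-(\theta-1)x_0+c'$. Indeed, take $x$ and $y$ uniformly in the balls of radius $\eps$ around $x_0$ and $y_0$. Then $\theta y-(\theta-1)x+c'$ lies within $O(\eps)$ of $z_0$, and its distribution has density $O(\eps^{-\dim K})$. So all three points would lie in $S_0$ with probability tending to $1$ as $\eps\to0$.

Finally, choose a compact set $S$ of density points of $S_0$ with $|S|>1/4$. Then $c'\notin S+(\theta-1)S-\theta S$, which contradicts Lemma \ref{lm:torus}.
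\end{proof}

\section{Conclusion}
\label{sec:concl}

We have shown that in dimension at least three the critical density for three-point patterns is $1/4$. The plane remains open. Our treatment of collinear patterns needs (\ref{eq:guth}) with some exponent below $3$, and no such estimate holds for $d=2$. Lemma \ref{lm:group} does not involve the dimension, so for these patterns what is missing is a substitute for the transference step.

We also have not determined $\rho(T)$ for an individual unequally spaced collinear triple. It is positive by \cite{Gra}, and at most $1/4$ by (\ref{eq:main}). Finally, the limiting argument gives no rate for the error term in (\ref{eq:krav}). It would be interesting to know whether $k(p)=p/4+O(1)$.

\end{document}
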